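\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lab}{\operatorname{lab}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Wb}{\overline{W}}
\newcommand{\rb}{\bar\rho}
\newcommand{\rf}{\rho^{\mathrm f}}
\newcommand{\rt}{\rho^{\mathrm t}}
\newcommand{\rh}{\rho^{\mathrm h}}
\newcommand{\rc}{\rho^{\mathrm c}}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}

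\title{Phase transitions of Gibbsian point processes\\ with purely repulsive forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Repulsive forces alone can cause a phase transition in a one-component particle system in Euclidean space. In every dimension $d\ge2$ we construct a smooth, radial, monotonically decreasing pair potential of finite range which, at every sufficiently high temperature, admits two stationary Gibbs processes with the same activity and different intensities. The potential can be taken arbitrarily close to a Gaussian, together with any given number of derivatives, and the transition survives small uniform perturbations. In particular, a decreasing Kac potential can have a first-order transition before the mean-field limit is taken. The proof rests on a criterion for long-range order in abstract spin spaces which requires no symmetry between the phases, no cluster expansion, and no knowledge of the ground states. The two Gibbs processes are then obtained from the GNZ equations and the weak compactness of Janossy densities.
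\end{abstract}

\section{Introduction}

Let $d\ge2$ and let $\mathbf N$ be the space of locally finite counting measures on $\R^d$. By a \textit{pair potential} we mean an even, measurable, bounded function $v:\R^d\to[0,\infty)$ with bounded support. A point process $\eta$ is a \textit{Gibbs process} with potential $v$ and \textit{activity} $z>0$ if it solves the GNZ equations of \citet{G76} and \citet{NZ},
\begin{equation}\label{GNZ}
\E\int f(x,\eta)\dd\eta(x)=\E\int f(x,\eta+\delta_x)\,\kappa(x,\eta)\dd x,
\qquad \kappa(x,\mu)=z\exp\Big(-\int v(x-y)\dd\mu(y)\Big),
\end{equation}
for all measurable $f:\R^d\times\mathbf N\to[0,\infty]$. For small $z$ there is only one such process in distribution. We say that $v$ has a \textit{first-order phase transition} at $z$ if there are two stationary Gibbs processes with activity $z$ and different intensities. The pressure is then not differentiable at $z$, see Section \ref{S2}.

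The word repulsive is often used for all potentials $v\ge0$, although these may have wells that bind points together. The \textit{force} between two points is repulsive at all distances only if $v(x)=\varphi(|x|)$ with a non-increasing function $\varphi$. We call such potentials \textit{decreasing}. Whether forces of this kind suffice for a phase transition has been discussed at least since the work of \citet{KM} and the simulations of \citet{AW}. To our knowledge no example has been established in Euclidean space.

In Theorem \ref{main} we answer this question. For every $d\ge2$ there is a decreasing potential $\Phi\in C_c^\infty(\R^d)$ such that
\[
\beta\Phi\ \text{ has a first-order phase transition for every sufficiently small }\beta>0 .
\]
For any $n_0\in\N$ the potential can be chosen as close to $\mathrm e^{-|x|^2}$ in $C^{n_0}$ as we please. A change of scale turns $\beta\Phi$ into the Kac potential $\gamma^d\Phi(\gamma\,\cdot)$ with $\gamma^d=\beta$, so the theorem gives phase coexistence for a decreasing Kac potential at all small $\gamma>0$.

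The potential is built in Section \ref{S4} as a sum of two parts. The first is very large, smooth, decreasing and positive definite. It makes the sum monotone, and its only other effect is to fix the density of points on large scales. The second part is arbitrary in sign. It gathers the points into clumps which are either diffuse or very tight, and it contains many thin spherical shells of random radii. Tight clumps can be positioned so as to avoid each other's shells, while a diffuse clump cannot avoid any. This produces a long-range preference for clumps of the same kind. Consequently, an interface between the two kinds costs much more than a seam between two unrelated configurations of the same kind.

Section \ref{S3} shows that this last property is enough. We cut independent copies of the system along their large interfaces and reassemble pieces of equal type. If large interfaces were frequent, the result would have a smaller free energy than the Gibbs measure.

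For the passage to $\R^d$ we use the central idea of \citet{B}, which is to work with \eqref{GNZ} and to extract limits from the weak $L^1$-compactness of Janossy densities. No continuity of the observables is needed, so our order parameter, which is defined through thresholds, passes to the limit along with the GNZ equations. In Section \ref{S5} these equations also separate the two phases and detect their difference in intensity, which is far too small to be read off from the energy estimates.

There are few rigorous results on phase transitions in the continuum. \citet{R71} treats the two-species Widom--Rowlinson model and \citet{DMPV} a repulsive Kac model with several species. For a single species, \citet{LMP} use an attractive pair potential and a four-body repulsion, \citet{HJLP} an attraction that refers to a fixed grid of boxes, and \citet{DR} saturated many-body interactions. \citet{OA,OB} obtains singularities of the free energy for stable radial potentials with decaying tails in three dimensions; monotonicity is not among their stated properties. \citet{BMP} prove a transition for hard disks in the hyperbolic plane. For repulsive Kac potentials the known results concern the limit $\gamma\to0$, see \citet{GP} and \citet{GK}. On that level \citet{LLWL} predict clustering when the Fourier transform changes sign, and no transition at high temperature for the Gaussian. In the opposite direction, \citet{GJM} exhibit a decreasing potential without any phase transition, so no theorem can cover all decreasing potentials.

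Several ingredients have precedents. Our criterion has the purpose of the theory of \citet{PS} and \citet{Z} and of its extension by \citet{BKL}, but it does not need control of correlations within a phase. Its proof combines the dead leaves construction of \citet{M} with the entropy argument behind Shearer's inequality \citep{CGFS}. The clumps come from the quadratic problem of \citet{MS}. Suppressing density fluctuations by a potential that acts only on long waves is the principle of stealthy systems \citep{TZS}, and Proposition \ref{ext} plays the role of the screening of \citet{SS}. Random modifications of a potential which create mean-field behavior appear in \citet{MK}.

\section{Basic properties}\label{S2}

A measurable $F:\mathbf N\to[0,\infty)$ is \textit{local and tame} if, for some bounded set $A$, it depends only on the restriction $\mu_A$ and satisfies $F(\mu)\le C(1+\mu(A))$. Point processes converge \textit{locally} if the expectations of all such functions converge \citep{GZ}. The following is a special case of Theorem 7.9 and Remark 7.10 of \citet{B}.

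\begin{prop}\label{compact}
Let $\xi_1,\xi_2,\dots$ be point processes in $\R^d$. Suppose that for some $z>0$ their Janossy densities of order $n$ on bounded sets are at most $z^n/n!$, for all $n\in\N$. Then a subsequence converges locally to a point process.
\end{prop}

Since $\kappa\le z$, Lemmata 3.1 and 3.2 of \citet{B} show that a Gibbs process with activity $z$, in $\R^d$ or on a torus, obeys this bound and has correlation functions bounded by $z^n$.

\begin{lemma}\label{limit}
Let $\xi_n$ be Gibbs processes with potential $v$ and activities $z_n\to z$ on cubic tori whose sides tend to infinity. Identify the tori with cubes centered at the origin. Then a subsequence converges locally to a stationary Gibbs process with activity $z$.
\end{lemma}
\begin{proof}
Proposition \ref{compact} gives a limit, which is stationary because each $\xi_n$ is invariant under the translations of its torus. Let $f$ be the indicator of the product of a bounded set and a local event. For large $n$, equation \eqref{GNZ} holds for $\xi_n$ with activity $z_n$. Apart from the factor $z_n$, both sides are expectations of fixed local and tame functions, so the equation holds in the limit. The uniqueness theorem for measures extends it to all $f$.
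\end{proof}

Let $\Xi_A(z)$ be the partition function in $A$ with empty boundary condition. The \textit{pressure} $p(z)$ is the limit of $|A|^{-1}\log\Xi_A(z)$ along growing cubes. It exists by subadditivity.

\begin{lemma}\label{basic}
Let $\eta$ be a Gibbs process with potential $v$ and activity $z$.
\begin{itemize}
\item[(i)] Conditioning on an event of positive probability whose indicator is unchanged by the addition of a point gives again such a Gibbs process.
\item[(ii)] For bounded $A$ we have $\E\big(\eta(A)-\int_A\kappa(x,\eta)\dd x\big)^2\le z|A|+z^2|A|^2\sup v$.
\item[(iii)] If $\eta$ is stationary with intensity $\iota$, then $p(z\mathrm e^s)\ge p(z)+\iota s$ for all $s\in\R$. Hence $p$ is not differentiable at a first-order phase transition.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), multiply $f$ in \eqref{GNZ} by the indicator. By \eqref{GNZ}, the left side of (ii) equals
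\[
\E\int_A\kappa(x,\eta)\dd x+\E\int_{A^2}\kappa(x,\eta)\kappa(y,\eta)\big(1-\mathrm e^{-v(x-y)}\big)\dd x\dd y .
\]
For (iii), let $A^-$ be a cube $A$ shrunk by the range of $v$. Jensen's inequality, the DLR equations \citep[Theorem 6.1]{B} and $v\ge0$ give $\mathrm e^{s\iota|A|}\le\E\,\mathrm e^{s\eta(A)}\le\Xi_A(z\mathrm e^s)/\Xi_{A^-}(z)$.
\end{proof}

\section{Long-range order in abstract spin spaces}\label{S3}

\subsection{The abstract result}

Let $(S,\mathcal S,\pi)$ be a probability space with a measurable \textit{label} map $S\to\{1,2\}$. Equip $\T=(\Z/L\Z)^d$ with the maximum distance, and write $\lab_i$ for the label of $\omega_i$ when $\omega\in S^\T$. Let $h_i:S^\T\to[0,\infty)$, $i\in\T$, be the translates of a measurable function $h_0$ which depends only on the spins within distance $r\in\N$ of the origin. Put $H=\sum_ih_i$ and define a probability measure $\PP=\mathrm e^{\mathcal F-H}\pi^\T$, where $\mathcal F$ is the normalizing constant. For $U\subset\T$ let $Z=\T\setminus U$, and let $\partial U$ be the set of sites within distance $r$ of both $U$ and $Z$. We consider two conditions with constants $\tau>0$, $c_*\ge0$, $C_*\ge1$.
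\begin{itemize}
\item[(P)] If $i,j$ are nearest neighbors and $\lab_i\ne\lab_j$, then $\max\{h_i,h_j\}\ge\tau$.
\item[(E)] For all $\omega\in S^\T$, $U\subset\T$ and $\sigma\in\{1,2\}$,
\[
-\log\int\mathrm e^{-H(\omega_U,\xi)}\dd\pi^Z(\xi)\le\sum_{i\in U}h_i(\omega)+c_*|Z|+C_*\sum_{i\in\partial U}\big(h_i(\omega)+\tau\one\{\lab_i\ne\sigma\}\big).
\]
\end{itemize}
The first is a Peierls condition. The second says that a configuration can be extended cheaply across a boundary on which it has low energy and constant label.

\begin{theorem}\label{LRO}
There is $\Lambda=\Lambda(d,r,C_*)$ with the following property. Let $\tau\ge\Lambda(1+c_*)$, and for each large $L$ consider a model which satisfies (P) and (E) with these constants as well as $\PP(\lab_0=1)=1/2$. Then
\[
\limsup_{L\to\infty}\PP(\lab_0\ne\lab_x)\le1/\tau,\qquad x\in\Z^d .
\]
\end{theorem}

\subsection{A proof of Theorem \ref{LRO}}

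Write $\mathcal D$ for relative entropy with respect to products of $\pi$. Then $\mathcal F=\mathcal D(\PP)+\E H$, so (E) with $U=\varnothing$ gives
\begin{equation}\label{meanh}
\E h_0\le\mathcal F/|\T|\le c_* .
\end{equation}
Fix $D=2rD'$ with $D'\in\N$ so large that $(1+1/(2C_*))^{D'-1}>2n_D$, where $n_D=(2D+1)^d$.

\medskip\noindent\textit{Step 1: Clusters.} Call $i$ bad if $h_i\ge\tau$. Joining bad sites at distance at most $D$ divides them into clusters. Fix $n\ge0$ and let $L$ be large. A cluster is \textit{small} if it fits into a cube with $n$ sites per side, and \textit{large} otherwise. A large cluster has at least $k_n=\max\{1,n/D\}$ sites. Let $I$ be the union of the large clusters, $I^u$ its $u$-neighborhood, and $\eta_n=\PP(0\in I)$.

For a small cluster $\mathcal C$, consider the nearest-neighbor edges that join different labels and have an endpoint in $\mathcal C$. By (P), and because the bad corners of a unit square lie in one cluster, each unit square contains an even number of these edges. They are therefore the edge boundary of a set $V(\mathcal C)$. As the complement of a cube is connected for $d\ge2$, we can take $V(\mathcal C)$ inside every cube of side at most $n$ that contains $\mathcal C$. Starting from $(\lab_i)$, flip the labels on $V(\mathcal C)$ successively for all small clusters, and call the result $\Sigma$. It has three properties.

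First, $\Sigma$ is constant across every edge with no endpoint in $I$. Second, $\Sigma=\lab$ on $I^D$. Indeed, the $D$-neighborhood of a large cluster is connected, misses $\mathcal C$, and is too large to lie in $V(\mathcal C)$. Third, sorting the small clusters by the side of the smallest cube containing them gives
\begin{equation}\label{flip}
\PP(\Sigma_0\ne\lab_0)\le\sum_{k=1}^n(2k)^d\eta_{k-1}.
\end{equation}

We show by induction on $n$ that
\begin{equation}\label{ind}
\limsup_{L\to\infty}\eta_n\le\mathrm e^{-\tau k_n/16}.
\end{equation}
If $\Lambda$ is large, the induction hypothesis and \eqref{flip} give $\PP(\Sigma_0\ne\lab_0)\le1/(2\tau)$ for large $L$. In particular $\theta_\sigma=\PP(\Sigma_0=\sigma)\ge1/4$ for both $\sigma$.

\medskip\noindent\textit{Step 2: Choosing a thickness.} Put $a_u=\E[h_0\one\{0\in I^u\}]$. Then $a_0\ge\tau\eta_n$. The sites of $I^D\setminus I$ are not bad, so $a_D\le a_0+\tau n_D\eta_n\le2n_Da_0$. By the choice of $D$ there is $u\in\{2r,4r,\dots,D-2r\}$ with
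\begin{equation}\label{pig}
C_*(a_{u+r}-a_{u-r})\le a_u/2 .
\end{equation}

\medskip\noindent\textit{Step 3: Local free energies.} Let $\mathcal G=(I,\Sigma)$, with Shannon entropy $\Ent(\mathcal G)$. For $A\subset\T$ let $\mathcal D_A$ be the relative entropy of the conditional law of $\omega_A$ given $\mathcal G$. This set function is increasing and supermodular. Order $\T$ and put $\mathcal D_i=\mathcal D_{\{j\le i\}}-\mathcal D_{\{j<i\}}\ge0$. Then $\mathcal D_A\le\sum_{i\in A}\mathcal D_i$ for all $A$, and $\sum_i\E\mathcal D_i=\mathcal D(\PP)+\Ent(\mathcal G)$. Thus $f_i=\mathcal D_i+\E[h_i\mid\mathcal G]\ge0$ satisfies
\begin{equation}\label{local}
\sum_i\E\big[f_i\one\{i\notin I^u\}\big]\le\mathcal F+\Ent(\mathcal G)-|\T|a_u .
\end{equation}

\medskip\noindent\textit{Step 4: Reassembling.} Fix $\sigma$ and take independent copies $\omega^{(1)},\omega^{(2)},\dots$ with law $\PP$. Let $l(i)$ be the first $l$ with $\Sigma^{(l)}_i=\sigma$, and put $\tilde\omega_i=\omega_i^{(l(i))}$. The copy accepted at $i$ has law $\PP(\,\cdot\mid\Sigma_i=\sigma)$ and is independent of the copies rejected at $i$. Let $U$ be the set of those $i$ which lie outside $(I^{(l)})^u$ for all $l\le l(i)$.

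The function $l(\cdot)$ is constant within distance $u\ge2r$ of each site of $U$. Hence $h_i(\tilde\omega)=h_i(\omega^{(l(i))})$ for $i\in U\cup\partial U$. Moreover, if $i\in\partial U$, then either $i\in I^{u+r}\setminus I^{u-r}$ in the accepted copy, or $i\in I^D$ in a rejected copy. The latter event, and also the event $i\in Z$, has probability at most $\sum_{l\ge1}(1-\theta_\sigma)^{l-1}n_D\eta_n\le4n_D\eta_n$.

Condition on all $\mathcal G^{(l)}$. This fixes $U$ and $l(\cdot)$, and the copies stay independent. So the relative entropy of $\tilde\omega_U$ is at most $\sum_{i\in U}\mathcal D_i^{(l(i))}$. By Jensen's inequality, $\mathcal F$ is at most this relative entropy plus the conditional mean of the left side of (E) at $\tilde\omega$. We apply (E), take expectations, and use $\lab=\Sigma$ on $I^D$. With $\E_{i}=\E[\,\cdot\mid\Sigma_i=\sigma]$ we obtain
\begin{align*}
\mathcal F\le\sum_i\Big(&\E_i\big[f_i\one\{i\notin I^u\}\big]+C_*\E_i\big[h_i\one\{i\in I^{u+r}\setminus I^{u-r}\}\big]\\
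&+4n_D\eta_n\big(c_*+C_*\E_i\big[h_i+\tau\one\{\lab_i\ne\Sigma_i\}\big]\big)\Big).
\end{align*}
Multiply by $\theta_\sigma$, add over $\sigma$, and insert \eqref{meanh}, \eqref{pig} and \eqref{local}. This gives
\[
a_u/2\le\Ent(\mathcal G)/|\T|+8n_DC_*(1+c_*)\eta_n .
\]
If $\Lambda\ge32n_DC_*$, it follows that $\Ent(\mathcal G)\ge\tau\eta_n|\T|/4$.

\medskip\noindent\textit{Step 5: The entropy of the large clusters.} If $I\ne\varnothing$, then $\Sigma$ is determined by its values on $I$ and the nearest neighbors of $I$. At most $(\mathrm en_D)^k$ possible clusters of size $k$ contain a given site. Summing over the possible values of $\mathcal G$ we get, for large $\Lambda$,
\[
\sum\mathrm e^{-\tau|I|/8}\le2\exp\Big(|\T|\sum_{k\ge k_n}\big(2^{2d+1}\mathrm en_D\mathrm e^{-\tau/8}\big)^k\Big)\le2\exp\big(|\T|\mathrm e^{-\tau k_n/16}\big).
\]
By Jensen's inequality, $\Ent(\mathcal G)\le\tau\eta_n|\T|/8+|\T|\mathrm e^{-\tau k_n/16}+\log2$. Together with Step 4 this proves \eqref{ind}.

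Finally, $\PP(\lab_0\ne\lab_x)\le2\PP(\Sigma_0\ne\lab_0)+(|x|_1+1)\eta_n$. Let $L\to\infty$ and then $n\to\infty$. \qed

\section{A decreasing potential and its free energy}\label{S4}

\subsection{The construction}

Fix $n_0\in\N$, put $k_0=21d(n_0+3)$, and fix an integer $k\ge k_0+3d+1$. Fix also a smooth non-increasing $\gamma:\R\to[0,1]$ with $\gamma=1$ on $(-\infty,0]$ and $\gamma(s)+\gamma(1-s)=1$. The large parameter is an integer $R$. From now on $C$ and $c$ denote positive constants that depend only on $d$, $k$ and the fixed cutoff functions, and all statements hold for $R$ sufficiently large. Put
\[
\lambda=(\log R)^{1/20},\qquad\ell=\lambda^{-20}R,\qquad\delta=R^{-20d}.
\]
Define
\begin{gather*}
G(x)=\gamma\big(\lambda^{20}(|x|-1)\big),\qquad B(x)=\gamma(2|x|/\delta-1),\qquad\theta(x)=\gamma(|x|/R-4d),\\
\Wb(x)=\lambda^{12}R^{-d}\gamma(|x|/R-2d),\qquad W(x)=\lambda^{-7}\gamma(|x|/R-2d)\sum_{j\ge0}o_j\,\psi(|x|/\delta-j),
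\end{gather*}
and $V=W-\Wb$. Here $\psi(s)=\gamma(2|s|-1/2)$, whose integer translates sum to one, and $o_j\in\{0,1\}$. A \textit{unit cube} is a cube $i+[0,1)^d$ with $i\in\Z^d$. Put $C_0=4d^d$. We fix the $o_j$ by the next lemma, which is proved in Appendix \ref{app}.

\begin{lemma}\label{shell}
The $o_j$ can be chosen such that the following holds.
\begin{itemize}
\item[(a)] If $|f|$ and the Lipschitz constant of $f$ are at most $R$, then $|V*f|\le1$.
\item[(b)] If a measure $\alpha$ has mass at most $C_0$ in each unit cube, then the set $\{V*\alpha<-\lambda^{10}\}$ has volume at most $\mathrm e^{-\lambda^{13}}R^d$ in each cube of side $R$.
\item[(c)] Let $y_1,\dots,y_n\in\R^d$ with $n\le\lambda^{1/2}R^d$. Every ball of radius $R^{-2}$ contains a set $F$ of positive volume such that $W$ vanishes within distance $3\delta$ of $x-y_l$ for all $x\in F$ and all $l$, and such that $|F|^{-1}\int_FW(x-y)\dd x\le2\lambda^{12}R^{-d}$ for all $y\in\R^d$.
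\end{itemize}
\end{lemma}

Let $P(s)$ be the largest number of points in $[0,s)^d$ with mutual distances at least $1$. Tiling shows that $\varrho s^d\le P(s)\le\varrho(s+1)^d$, where $\varrho=\lim_{s\to\infty} s^{-d}P(s)>0$. Write $P=P(R)$ and
\[
a=\int\Wb,\qquad b=-\log\int B,\qquad b'=b-a\varrho/2 .
\]
Thus $a$ is of order $\lambda^{12}$, and $b,b'$ are of order $\lambda^{20}$. Let
\[
\mathcal M(x)=\frac1{(k-1)!}\int_0^\infty s^{k-1}\mathrm e^{-s}(4\pi\ell^2s)^{-d/2}\mathrm e^{-|x|^2/(4\ell^2s)}\dd s ,
\]
whose Fourier transform is $(1+\ell^2|q|^2)^{-k}$. With $\Theta=R^{-d}\,\theta*\theta$ we finally put
\[
K=R^{k_0}\Theta\mathcal M,\qquad\Phi_R=2K+2\lambda^{30}G-2b'B+V .
\]

\begin{lemma}\label{mono}
The function $\Phi_R$ is a decreasing pair potential of class $C^{n_0}$ and vanishes for $|x|\ge10dR$. If first $k$ and then $R$ is large, $\Phi_R(2\ell\sqrt k\,x)/(2K(0))$ is arbitrarily close to $\mathrm e^{-|x|^2}$ in $C^{n_0}(\R^d)$.
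\end{lemma}
\begin{proof}
Write $r=|x|$. The functions $\mathcal M$ and $\Theta$ are non-increasing in $r$, the latter as a convolution of two such functions, and $\Theta\ge c$ for $r\le3dR$. Differentiating $\mathcal M$ and keeping only $s\in[1+r/\ell,2+r/\ell]$ gives $-\partial_r\mathcal M\ge cr\ell^{-d-2}\mathrm e^{-2r/\ell}$. Hence
\[
-\partial_rK\ge crR^{k_0-7d-2},\qquad r\le3dR .
\]
The remainder $\Phi_R-2K$ is constant for $r\le\delta/4$ and zero for $r\ge3dR$, and its derivative is at most $C\lambda^{20}\delta^{-2}r$ in modulus. As $k_0>47d+2$, the sum is non-increasing, and so it is non-negative.

We have $\mathcal M(2\ell\sqrt k\,x)/\mathcal M(0)=\E\exp(-k|x|^2/Y)$, where $Y$ is gamma distributed with shape $k-d/2$. This tends to the Gaussian in $C^{n_0}$ as $k\to\infty$, and for fixed $k$ it vanishes at infinity together with its first $n_0$ derivatives. The factor $\Theta(2\ell\sqrt k\,x)/\Theta(0)$ is a fixed smooth function of $\lambda^{-20}x$ and so has no effect as $R\to\infty$. The rescaled remainder has $C^{n_0}$-norm at most $R(R/\delta)^{n_0}$, which is negligible compared with $K(0)\ge cR^{k_0-d}$.
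\end{proof}

\subsection{Lower bounds for the free energy}

We work on the torus $\R^d/LR\Z^d$ with $L$ large, divided into the \textit{blocks} $Q_i=Ri+[0,R)^d$, $i\in\T$. Put $r_0=12d$ and $r=5r_0$, and write $j\approx i$ if the distance of $i$ and $j$ is at most $r_0$. A \textit{density} is a bounded measurable function $\rho\ge0$. We write $|\rho|=\int\rho$, $\rho_i=\rho\one_{Q_i}$, $\rho_U=\sum_{i\in U}\rho_i$, and $\ip\alpha{F\alpha'}=\int\alpha\,(F*\alpha')$. For $t\in[-1,1]$ let
\[
m=1+t\lambda^{-9},\qquad\rb=m\varrho,\qquad\zeta=2m\lambda^{30}+2\rb\int K,\qquad e_*=\lambda^{30}m^2P+\rb^2R^d\int K .
\]
All estimates are uniform in $t$ and $L$. The mean-field \textit{free energy} is
\begin{equation}\label{free}
\mathcal E(\rho)=\int\rho(\log\rho-1-\zeta)+\tfrac12\ip\rho{\Phi_R\rho}+|\T|e_* .
\end{equation}

For $x\in Q_i$ put $\mu(x)=B*\rho_i(x)$ and $\nu(x)=G*\rho_i(x)$, so that $\mu\le\nu$. Call $x$ \textit{heavy} if $\nu>4$, \textit{tight} if $\nu\le4$ and $\mu\ge1/2$, and \textit{fluid} otherwise. Let $\rh,\rt,\rf$ be the corresponding parts of $\rho$ and let $\rc=\rh+\rt$. Subdividing into cubes of side $1/d$ shows that $\rt+\rf$ has mass at most $C_0$ in each unit cube. We put $\lab_i=2$ if $|\rc_i|>|\rho_i|/2$ and $\lab_i=1$ otherwise. The labels do not depend on $t$.

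For functions on $\R^d$ let $\|f\|^2=\ip f{\mathcal Mf}$, the dual of the Sobolev norm of order $k$ at scale $\ell$. By the product rule and duality,
\begin{equation}\label{mult}
\|\chi f\|\le C\|f\|\quad\text{if the derivatives of $\chi$ of each order $n\le k$ are bounded by $C\ell^{-n}$.}
\end{equation}
Extending $\rho$ periodically where necessary, define
\begin{align*}
g_i&=\ip{\rho_i}{G\rho_i}-2m|\rho_i|+m^2P,&
E_i&=\int\rho_i(\log\rho_i-1)+\lambda^{30}g_i-b'\ip{\rho_i}{B\rho_i},\\
X_i&=\ip{\rho_i}{(\lambda^{30}G-b'B)(\rho-\rho_i)}\ge0,&
S_i&=R^{k_0-d}\int_{Q_i}\|\theta(\cdot-x)(\rho-\rb)\|^2\dd x,\\
Y_i&=\ip{\rf_i}{V(\rc+\tfrac12\rf)},&
e_i&=E_i+X_i+S_i+Y_i+\tfrac12\ip{\rc_i}{V\rc}.
\end{align*}
These depend only on the blocks $j\approx i$. Since $\sum_iS_i=\ip{\rho-\rb}{K(\rho-\rb)}$, we have
\begin{equation}\label{sum}
\mathcal E(\rho)=\sum_i(E_i+X_i+S_i)+\tfrac12\ip\rho{V\rho}=\sum_ie_i .
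\end{equation}
For $x,x'\in Q_i$ the function $\theta(\cdot-x)$ equals one on the support of $\Wb(x'-\cdot)$, and the Sobolev norm of $\Wb$ is at most $C\lambda^{12}R^{-d/2}$. Therefore
\begin{equation}\label{frozen}
|\Wb*\rho-a\rb|\le R^{-d}\sqrt{S_i}\quad\text{on }Q_i .
\end{equation}

\begin{lemma}\label{block}
There is a constant $C_1$ such that $s_i=E_i-\frac12a\rb|\rc_i|-b(1-m)|\rt_i|+C_1\lambda^{10}R^d$ satisfies
\begin{itemize}
\item[(i)] $s_i\ge\lambda^{10}R^d$ and $\lambda^{30}\int\nu\rh_i\le10s_i$,
\item[(ii)] $\big||\rho_i|-mP\big|+|\rh_i|\le C\lambda^{-20}s_i$, $\ |\rh_i|^2\le C\lambda^{-30}R^ds_i$, and $|\rho_i|^2\le CR^ds_i$,
\item[(iii)] $\int_A\rf\le3\lambda^{-13}s_i$ for all $A\subset Q_i$ with $|A|\le\mathrm e^{-\lambda^{13}}R^d$,
\item[(iv)] $\int_A\rho\log^+\rho\le3s_i+b\int_A\rt$ for all $A\subset Q_i$.
\end{itemize}
\end{lemma}
\begin{proof}
Take a Poisson process on $Q_i\times[0,\infty)$ with intensity $\rho_i(x)\dd x\dd s$, and keep a point if no earlier point lies at distance less than $1$. At most $P$ points are kept. By Mecke's equation their mean number is at least $\int\rho_i/\nu$. So $\int\rho_i/\nu\le P$, which is the Caro--Wei inequality. It implies
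\begin{equation}\label{CW}
g_i\ge\int\frac{(\nu-m)^2}\nu\,\rho_i,\qquad g_i\ge\frac{(|\rho_i|-mP)^2}P,\qquad|\rh_i|^2\le P\int\nu\rh_i,
\end{equation}
the last two by the Cauchy--Schwarz inequality.

For $A$ as in (iii) let $q=1+\rho+\mathrm e^b\mu+\mathrm e^{\lambda^{13}}\one_A$. Then $\int_{Q_i}q\le2R^d+2|\rho_i|$. From $\rho(\log\rho-1)\ge\rho\log q-q$ and \eqref{CW} we get
\[
s_i\ge(C_1\lambda^{10}-2)R^d+\tfrac12\lambda^{30}g_i+\int u\rho_i,
\]
where
\[
u=\log q-2-b'\mu+\lambda^{30}\frac{(\nu-m)^2}{2\nu}-\tfrac12a\rb\,\one_{\text{not fluid}}-b(1-m)\one_{\text{tight}} .
\]
At a heavy point, $u\ge\log q+\lambda^{30}\nu/10$. At a fluid point either $\mu\le1/b$, or $\log q\ge b-\log b\ge\frac32b'\mu$. In both cases $u\ge\frac13\log q-3$. At a tight point we have
\[
-b'\mu+\lambda^{30}(\nu-m)^2/8\ge-b'm-C\lambda^{10}\quad\text{and}\quad b'm+\tfrac12a\rb+b(1-m)=b .
\]
Since $\log q\ge b-1$ there, $u\ge(\log q-b)^+-C\lambda^{10}$. As $|\rt_i|+|\rf_i|\le C_0R^d$, a large $C_1$ gives
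\[
s_i\ge\lambda^{10}R^d+\tfrac12\lambda^{30}g_i+\tfrac1{10}\lambda^{30}\int\nu\rh_i+\tfrac13\int(\rf_i+\rh_i)\log q+\int\rt_i(\log q-b)^+ .
\]
This yields (i), (iii) and (iv). Part (ii) follows from this bound and \eqref{CW}, using $R^d\le\lambda^{-10}s_i$.
\end{proof}

Define the \textit{defect} of a block, and its variant relative to $\sigma\in\{1,2\}$, by
\[
\Delta_i=s_i+X_i+S_i+Y_i^++\tfrac12\ip{\rc_i}{W\rc}+\tfrac12\ip{\rc_i}{\Wb\rf},\qquad
\Delta_{i,\sigma}=\Delta_i+\lambda^{12}R^d\one\{\lab_i\ne\sigma\}.
\]
All summands are non-negative. The mass that does not belong to phase $\sigma$ is $w_{i,1}=|\rc_i|$ or $w_{i,2}=|\rf_i|+|\rh_i|$, respectively.

\begin{lemma}\label{defect}
\begin{itemize}
\item[(i)] $\big|e_i-\Delta_i-b(1-m)|\rt_i|\big|\le C\lambda^{10}R^d+C\lambda^{-1}\sum_{j\approx i}\Delta_j$.
\item[(ii)] If $0\le\alpha\le\rf_i$ and $0\le\alpha'\le\rho$, then $|\ip\alpha{V\alpha'}|\le C\sum_{j\approx i}\Delta_j$.
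\item[(iii)] $\lambda^{12}w_{i,\sigma}\le C\Delta_{i,\sigma}$. If $i,l$ are nearest neighbors with different labels, then $\Delta_i+\Delta_l\ge c\lambda^{12}R^d$.
\item[(iv)] If $0\le\alpha\le\rho_i$ and $0\le\alpha'\le\rho_l$, then $|\ip\alpha{V\alpha'}|\le C\sum_j\Delta_{j,1}$ and $\ip\alpha{W\alpha'}\le C\sum_j\Delta_{j,2}$, where $j$ runs over the sites with $j\approx i$ or $j\approx l$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\alpha,\alpha'$ be as in (ii). We have $V\ge-\lambda^{12}R^{-d}$ and $|\alpha|\le C_0R^d$. So the heavy part of $\alpha'$ contributes at least $-C\lambda^{12}\sum_{j\approx i}|\rh_j|$ to $\ip\alpha{V\alpha'}$. The convolution of $V$ with the rest of $\alpha'$ is at least $-C\lambda^{12}$, and by Lemma \ref{shell}(b) it is at least $-\lambda^{10}$ outside a set to which Lemma \ref{block}(iii) applies. Hence
\begin{equation}\label{lower}
\ip\alpha{V\alpha'}\ge-C\lambda^{10}R^d-C\lambda^{-1}\sum_{j\approx i}s_j .
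\end{equation}
With $\alpha''=\rc+\frac12\rf\ge\frac12\alpha'$ we can write
\[
Y_i=\tfrac12\ip\alpha{V\alpha'}+\ip\alpha{V(\alpha''-\tfrac12\alpha')}+\ip{\rf_i-\alpha}{V\alpha''}.
\]
Applying \eqref{lower} to the last two terms proves (ii). Substituting $\Wb*\rc=\Wb*\rho-\Wb*\rf$ in $e_i$ gives
\[
e_i-\Delta_i-b(1-m)|\rt_i|=-C_1\lambda^{10}R^d-Y_i^--\tfrac12\int\rc_i\,(\Wb*\rho-a\rb).
\]
Thus (i) follows from \eqref{lower}, \eqref{frozen} and Lemma \ref{block}(ii).

If $\Delta_{i,\sigma}\ge\lambda^{12}R^d$, the first claim of (iii) follows from $w_{i,\sigma}\le|\rho_i|\le mP+C\lambda^{-20}\Delta_i$. Otherwise $\lab_i=\sigma$ and $|\rho_i|\ge P/2$, and we use $\Delta_i\ge\frac12\lambda^{12}R^{-d}|\rc_i||\rf_i|$ and Lemma \ref{block}(ii). For the second claim let $\lab_i=2$. We may assume $\Delta_i,\Delta_l\le\lambda^{12}R^d$. Then $|\rc_i|,|\rf_l|\ge P/4$, and $\Wb=\lambda^{12}R^{-d}$ on $Q_i-Q_l$.

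For (iv), note that (iii), Lemma \ref{block}(ii) and $|\rho_l|\le C_0R^d+|\rh_l|$ give
\begin{equation}\label{prod}
\lambda^{12}R^{-d}w_{i,\sigma}|\rho_l|\le C(\Delta_{i,\sigma}+\Delta_l).
\end{equation}
Split $\alpha$ and $\alpha'$ into their fluid and non-fluid parts. For a pair with a fluid factor, (ii) bounds the $V$-interaction and \eqref{prod} with $\sigma=2$ bounds the $\Wb$-interaction. For the non-fluid pair, the $W$-interaction is at most $2\Delta_i$ and \eqref{prod} with $\sigma=1$ bounds the $\Wb$-interaction.
\end{proof}

\subsection{Extending a density}

Put $\bar e_1=0$ and $\bar e_2=b(1-m)mP$. Note that $|\bar e_2|\le C\lambda^{11}R^d$.

\begin{prop}\label{ext}
Let $\rho$ be a density, $U\subset\T$, $Z=\T\setminus U$ and $\sigma\in\{1,2\}$. There is a density $\rho'$ with $\rho'_U=\rho_U$ and
\[
\mathcal E(\rho')\le\sum_{i\in U}e_i(\rho)+(\bar e_\sigma+C\lambda^{10}R^d)|Z|+C\sum_{i\in\partial U}\Delta_{i,\sigma}(\rho).
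\]
For $j\in Z$ it satisfies $|\rho_j'|\le CR^d+|\rho_j|\one\{j\text{ is adjacent to }U\}$.
\end{prop}
\begin{proof}
Call a quantity \textit{admissible} if its modulus is at most $C\lambda^{10}R^d|Z|+C\sum_{i\in\partial U}\Delta_{i,\sigma}(\rho)$. Primes refer to $\rho'$.

\medskip\noindent\textit{Step 1: The construction.} Let $0\le\chi\le1$ be a cutoff as in \eqref{mult} which equals one on the blocks of $U$ and vanishes at distance at least $\ell$ from them. Repeat an optimal $1$-separated subset of $[0,\lambda^{20})^d$ with period $\lambda^{20}+1$, and dilate the result by $1+5\lambda^{-20}$. This gives a periodic $(1+5\lambda^{-20})$-separated set whose density $\varrho'$ satisfies $c\lambda^{-20}\le\varrho-\varrho'\le C\lambda^{-20}$. For $j\in Z$ let $0\le\phi_j\le1$ be $\ell^{-1}$-Lipschitz, equal to one at distance at least $3\ell$ from $Q_j^{\mathsf c}$, and zero at distance at most $2\ell$ from it.

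For each point $u\in Q_j$ of the periodic set we place a \textit{clump} of mass $m\phi_j(u)$. If $\sigma=1$, it is a fixed smooth bump rescaled to the ball of radius $\lambda^{-20}$ around $u$. If $\sigma=2$, it is uniform on a ball of radius $\delta/4$ whose center lies within $R^{-2}$ of $u$ and is chosen in Step 5. Let $\Psi$ be the sum of the clumps. Different clumps do not interact through $G$, and
\begin{equation}\label{mass}
0\le mP-|\Psi_j|\le C\lambda^{-20}R^d,\qquad j\in Z .
\end{equation}
Fix a smooth $\Gamma_0$, supported in the unit ball, with integral one and vanishing moments of orders $1,\dots,k$. Let $\Gamma(x)=R^{-d/2}\Gamma_0(x/\sqrt R)$ and
\[
\Upsilon=(1-\chi)\rb-\Gamma*\Psi,\qquad\rho'=\chi\rho+\Psi+\Upsilon .
\]
Comparing sums with integrals over period cells gives $|\Gamma*\Psi-m\varrho'\sum_j\phi_j|\le C\lambda^{20}R^{-1/2}$. Also $\chi=0$ on the support of $\Gamma*\Psi$. Hence $0\le\Upsilon\le C$, and $\Upsilon\le C\lambda^{-20}$ at distance at least $3\ell$ from the boundaries of the blocks. Moreover $\Upsilon$ is $C$-Lipschitz and vanishes on the blocks of $U$. So $\rho'$ is a density with $\rho'_U=\rho_U$ and the asserted masses. By Lemma \ref{block}(ii), the sums of $|\rho_j'|$ and of $R^{-d}|\rho'_j|^2$ over the blocks within distance $r_0$ of $Z$ are admissible.

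\medskip\noindent\textit{Step 2: The terms $S_i$.} We have $\rho'-\rb=\chi(\rho-\rb)+\sum_{j\in Z}(\Psi_j-\Gamma*\Psi_j)$. Since $|1-\hat\Gamma(q)|\le C(\sqrt R|q|)^{k-d}$,
\[
\|\Psi_j-\Gamma*\Psi_j\|^2\le CR^{2d}(R/\ell^2)^{k-d}\le R^{-k_0-1/2}.
\]
By \eqref{mult} we get $S_i'\le CS_i+1$ for all $i$, and $S_i'\le1$ at distance more than $r_0$ from $U$. At distance more than $r_0$ from $Z$ we have $S_i'=S_i$. Thus $\sum_iS_i'-\sum_{i\in U}S_i$ is admissible.

\medskip\noindent\textit{Step 3: The terms $E_i$ and $X_i$.} For $i\in U$ we have $E_i'=E_i$. The contribution to $\sum_iX_i'$ of pairs of blocks of $U$ is at most $\sum_{i\in U}X_i$.

Consider next all $G$-interactions with at least one point in a block of $Z$, except $\ip\Psi{G\Psi}$. Those near the block boundaries are bounded by $C\sum(\int_A\rho')^2$, summed over the unit cubes $A$ within distance $4\ell$ of the boundary of a block of $Z$. There are at most $C\lambda^{-20}R^d|Z|$ such cubes, and $\int_A\rho'\le C+\int_A\chi\rh$. The squares $(\int_A\rh)^2$ for $A\subset Q_j$ sum to at most $C\int\nu\rh_j$. The remaining interactions have a factor $\Upsilon\le C\lambda^{-20}$. By Lemma \ref{block}(i), the product of $\lambda^{30}$ with all these interactions is admissible. For $j\in Z$ the rest of $\lambda^{30}g_j'$ is, by \eqref{mass},
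\[
\lambda^{30}\big(\ip{\Psi_j}{G\Psi_j}-2m|\rho_j'|+m^2P\big)\le\lambda^{30}m(mP-|\Psi_j|)\le C\lambda^{10}R^d .
\]

Off the clumps, $\rho'\log\rho'\le C+C\chi\rho\log^+\rho$. The support of $\chi$ carries tight mass at most $C\lambda^{-20}R^d$ in each block of $Z$. So Lemma \ref{block}(iv) bounds this part of the entropy by an admissible amount. On the clumps of $Q_j$ the entropy is at most $CR^d\log\lambda$ if $\sigma=1$, and at most $bmP+CR^d$ if $\sigma=2$. In the second case $b'\ip{\rho_j'}{B\rho_j'}\ge b'm^2P-CR^d$, while in the first case we drop this term. Altogether, up to an admissible error,
\begin{equation}\label{short}
\sum_i(E_i'+X_i')\le\sum_{i\in U}(E_i+X_i)+\one\{\sigma=2\}\,mP(b-b'm)|Z| .
\end{equation}

\medskip\noindent\textit{Step 4: The shells for $\sigma=1$.} For either $\sigma$,
\[
\sum_{i\in U}\big(Y_i+\tfrac12\ip{\rc_i}{V\rc}\big)-\tfrac12\ip{\rho_U}{V\rho}=\tfrac12\ip{\rf_U}{V\rc_Z}-\tfrac12\ip{\rc_U}{V\rf_Z},
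\]
which is admissible by Lemma \ref{defect}(ii). In view of \eqref{sum}, \eqref{short} and $b-b'm-a\rb/2=b(1-m)$, it remains to show that, up to an admissible error,
\begin{equation}\label{goal}
\ip{\rho'}{V\rho'}\le\ip{\rho_U}{V\rho}-\one\{\sigma=2\}\,a\rb\,mP|Z| .
\end{equation}
Let $\sigma=1$. Lemma \ref{shell}(a) applies to $\Psi+\Upsilon$, so all terms with this factor are admissible. What is left is
\[
\ip{\chi\rho}{V\chi\rho}-\ip{\rho_U}{V\rho}=\ip{2\rho_U+\chi\rho_Z}{V\chi\rho_Z}-\ip{\rho_U}{V\rho_Z},
\]
and this is admissible by Lemma \ref{defect}(iv).

\medskip\noindent\textit{Step 5: The shells for $\sigma=2$.} Apply \eqref{frozen} to $\rho'$ on the blocks within distance $r_0$ of $Z$, and to $\rho$ on those among them that belong to $U$. With Step 2 and \eqref{mass} we obtain
\[
\ip{\rho'}{\Wb\rho'}\ge\ip{\rho_U}{\Wb\rho}+a\rb\,mP|Z|
\]
up to an admissible error. Since $W\ge0$,
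\[
\ip{\rho'}{W\rho'}\le\ip{\rho_U}{W\rho}+\ip{\chi\rho_Z}{W\rho}+2\ip\Upsilon{W\rho'}+\ip\Psi{W(2\chi\rho+\Psi)} .
\]
The second term on the right is admissible by Lemma \ref{defect}(iv). So is the third, because $|\Upsilon_j|\le C\lambda^{-20}R^d$ and Lemma \ref{shell}(a) give $W*\Upsilon\le2$.

For the last term we choose the centers of the clumps. Take a maximal $2\delta$-separated set of tight points in each block. The $\delta$-balls around them are disjoint and have mass at least $1/2$. As $\nu\le4$ at these points, there are at most $CR^d$ of them per block. The $2\delta$-balls around them carry $\rt$. Now place the clumps one after the other. For a clump in $Q_j$, apply Lemma \ref{shell}(c) to these points and the earlier centers, in the blocks $i\approx j$. For every center in $F$, the clump has no $W$-interaction with $\rt$ or with an earlier clump. Averaging over $F$ gives a center for which its interaction with $\chi(\rho-\rt)$ is at most
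\[
C\lambda^{12}R^{-d}\sum_{i\approx j}\int_{Q_i}\chi(\rho-\rt).
\]
Its self-interaction is at most $1$. There are at most $P$ clumps per block, so the total is admissible by Lemma \ref{defect}(iii). This proves \eqref{goal}.
\end{proof}

\section{First-order phase transitions for decreasing potentials}\label{S5}

\begin{theorem}\label{main}
Let $d\ge2$, $n_0\in\N$ and $\varepsilon>0$. There are a function $\Phi(x)=\varphi(|x|)$ in $C_c^\infty(\R^d)$ and constants $r_\Phi,\beta_0,\varepsilon_0>0$ such that
\[
\varphi'<0\ \text{ on }(0,r_\Phi),\qquad\varphi=0\ \text{ on }[r_\Phi,\infty),\qquad\big\|\Phi-\mathrm e^{-|\cdot|^2}\big\|_{C^{n_0}}<\varepsilon,
\]
and such that $\beta\Phi$ has a first-order phase transition at some activity $z_\beta$ for every $\beta\in(0,\beta_0]$. The products $\beta z_\beta$ stay in a compact subset of $(0,\infty)$. The same conclusion holds for every pair potential $\tilde\Phi$ that vanishes for $|x|\ge r_\Phi$ and satisfies $\sup|\tilde\Phi-\Phi|\le\varepsilon_0$.
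\end{theorem}

\subsection{Notation and preliminaries for the proof of Theorem \ref{main}}

Choose $k$ according to Lemma \ref{mono} and fix a large $R$. Let $\tilde\Phi$ be a pair potential that vanishes for $|x|\ge11dR$ and satisfies $\sup|\tilde\Phi-\Phi_R|\le R^{-4d}$. Divide the blocks into congruent cubic \textit{cells}, so small that
\begin{equation}\label{osc}
|\tilde\Phi(x-y)-\Phi_R(x'-y')|\le R^{-3d}
\end{equation}
whenever $x,x'$ lie in one cell and $y,y'$ lie in one cell. Let $N$ be a real number which is large in terms of $R$ and the cells. We study the potential $\tilde\Phi/N$ at the activity $z=N\mathrm e^{\zeta}$, where $\zeta=\zeta(t)$. A configuration $\omega$ defines the density which equals $\omega(A)/(N|A|)$ on each cell $A$. Labels, defects and the $e_i$ of $\omega$ are those of this density $\rho$.

Let $S$ be the space of finite configurations in a block. Under $\pi$ the cells are independent, and each contains $n$ independent uniform points with probability $1/((n+1)(n+2))$. The Gibbs process on the torus has a $\pi^\T$-density proportional to
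\[
\exp\Big(-\frac1N\sum_{\{x,y\}\subset\omega}\tilde\Phi(x-y)\Big)\prod_A\frac{(z|A|)^{n_A}(n_A+1)(n_A+2)}{n_A!},\qquad n_A=\omega(A).
\]
Attribute half of each pair energy to the block of either point. By Stirling's formula and \eqref{osc}, the density is proportional to $\mathrm e^{-H_0}$, where
\begin{equation}\label{disc}
H_0=N\sum_i(e_i+\err_i),\qquad|\err_i|\le R^{-2d}\Big(1+\sum_{j\approx i}|\rho_j|^2\Big).
\end{equation}
The $\err_i$ are translates of each other, and $\err_i$ depends only on the blocks $j\approx i$. By Lemma \ref{block}(ii), Lemma \ref{defect}(i) remains true with $e_i+\err_i$ in place of $e_i$.

\begin{lemma}\label{fill}
For all $\omega$, $U$ and $\sigma$,
\[
-\frac1N\log\int\mathrm e^{-H_0(\omega_U,\xi)}\dd\pi^Z(\xi)\le\sum_{i\in U}(e_i+\err_i)+(\bar e_\sigma+C\lambda^{10}R^d)|Z|+C\sum_{i\in\partial U}\Delta_{i,\sigma}.
\]
\end{lemma}
\begin{proof}
Take $\rho'$ from Proposition \ref{ext}. Restrict the integral to those $\xi$ which have $\lfloor N\int_A\rho'\rfloor$ points in each cell $A$ of $Z$. Let $\Omega$ be the sum of $1+R^{-d}|\rho'_j|^2$ over the sites within distance $2r_0$ of $Z$. It is admissible in the sense of that proof. For large $N$ the restricted set has measure at least $\mathrm e^{-N\Omega}$.

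Averaging $\rho'$ over cells does not increase the entropy term of \eqref{free}, and it changes the interaction by at most $C\Omega$, by \eqref{osc}. Rounding down does not increase the interaction, as $\Phi_R\ge0$. By convexity it increases the entropy term by $o(1)$ per block as $N\to\infty$, uniformly in $\rho'$. Finally, by \eqref{disc} and Lemma \ref{block}(ii), the sum of all $\err_i(\omega_U,\xi)$ differs from $\sum_{i\in U}\err_i(\omega)$ by an admissible amount.
\end{proof}

\begin{lemma}\label{order}
For every large $L$ there is $t_L\in[-1,1]$ for which the Gibbs process on the torus has $\PP(\lab_0=1)=1/2$. For these parameters $\E\Delta_0\le C\lambda^{11}R^d$, and
\[
\limsup_{L\to\infty}\PP(\lab_0\ne\lab_x)\le1/\lambda,\qquad x\in\Z^d .
\]
\end{lemma}
\begin{proof}
As relative entropy is non-negative, $\E H_0\le-\log\int\mathrm e^{-H_0}\dd\pi^\T$. Lemma \ref{fill} with $U=\varnothing$ and Lemma \ref{defect}(i) therefore give, for both $\sigma$,
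\begin{equation}\label{apriori}
\E\big[\tfrac12\Delta_0+b(1-m)|\rt_0|\big]\le\bar e_\sigma+C\lambda^{10}R^d .
\end{equation}
In particular $\E\Delta_0\le C\lambda^{11}R^d$ for all $t$. Let $(t,\sigma)=(-1,1)$ or $(t,\sigma)=(1,2)$. Then $b|1-m|$ is of order $\lambda^{11}$, and by Lemma \ref{block}(ii) inequality \eqref{apriori} implies
\[
\E\big[\tfrac14\Delta_0+c\lambda^{11}w_{0,\sigma}\big]\le C\lambda^{10}R^d .
\]
If $\lab_0\ne\sigma$, then $w_{0,\sigma}\ge|\rho_0|/2\ge P/4-C\lambda^{-20}\Delta_0$. Hence $\PP(\lab_0\ne\sigma)\le C/\lambda$. The law of the process is continuous in $t$, and so $t_L$ exists.

Now put
\[
h_i=N\Big(e_i+\err_i+C_2\lambda^{11}R^d+\lambda^{-1/2}\sum_{j\approx i}(\Delta_j-\Delta_i)\Big).
\]
Then $\sum_ih_i-H_0$ is constant. For a large constant $C_2$, Lemma \ref{defect}(i) gives $h_i\ge N\Delta_i/2$. By Lemma \ref{defect}(iii), condition (P) holds with $\tau=cN\lambda^{12}R^d$. The last terms of the $h_i$ cancel in the sum over $U$, except for contributions from $\partial U$. So Lemma \ref{fill} gives (E) with $c_*=CN\lambda^{11}R^d$ and $C_*=C$. Since $r$ and $C_*$ do not depend on $R$, while $\tau/(1+c_*)\ge c\lambda$, Theorem \ref{LRO} applies for large $R$.
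\end{proof}

\subsection{A proof of Theorem \ref{main}}

\textit{Two Gibbs processes.} Pass to a subsequence along which $t_L\to t$ and, by Lemma \ref{limit}, the processes on the tori converge locally to a Gibbs process $\eta$ with activity $z=N\mathrm e^{\zeta(t)}$. Labels are local functions. Hence $\eta$ satisfies $\PP(\lab_0=2)=1/2$ and $\PP(\lab_0\ne\lab_x)\le1/\lambda$ for all $x$. It also satisfies $\E\Delta_0\le C\lambda^{11}R^d$. To see this, truncate $\Delta_0$, which is continuous in $t$, and use the common bound on the Janossy densities.

Let $Y$ be the upper limit of the proportion of blocks with label $2$ in growing cubes. By the ergodic theorem, $Y$ is the conditional probability of $\{\lab_0=2\}$ given the $R\Z^d$-invariant events, and $2\E[Y(1-Y)]\le1/\lambda$. So the events $\{Y>1/2\}$ and $\{\lab_0=2\}$ differ by probability $\E\min\{Y,1-Y\}\le1/\lambda$. The addition of a point does not change $Y$. Let $\eta_1$ and $\eta_2$ be $\eta$ conditioned on $\{Y\le1/2\}$ and $\{Y>1/2\}$, with expectations $\E_1$ and $\E_2$. By Lemma \ref{basic}(i) they are Gibbs processes with activity $z$. They are invariant in law under $R\Z^d$, and
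\begin{equation}\label{pure}
\E_\sigma\Delta_{0,\sigma}\le C\lambda^{11}R^d .
\end{equation}

\medskip\noindent\textit{Their intensities.} For a cell $A\subset Q_0$ let $\rho_A$ be the value of $\rho$ on $A$ and $q_A=(N|A|)^{-1}\int_A\kappa(x,\eta_\sigma)\dd x$. Lemma \ref{basic}(ii) shows that $\rho_A-q_A\to0$ in $L^2$ as $N\to\infty$, uniformly in $t$, $\tilde\Phi$ and the Gibbs process. By \eqref{osc},
\[
|\log q_A-\zeta+\Phi_R*\rho|\le R^{-3d}\sum_{j\approx0}|\rho_j|\quad\text{on }A .
\]
The bound on the correlation functions shows that all moments of $\rho_A$ and $|\rho_j|$, and hence of $|\log q_A|$, are bounded uniformly in $N$. Therefore $\rho_A\log(\rho_A/q_A)\to0$ in probability and in $L^1$. With Lemma \ref{block}(ii) and \eqref{pure} we conclude, for large $N$, that
\begin{equation}\label{EL}
\Big|\E_\sigma\int_{Q_0}\rho\,(\log\rho-\zeta+\Phi_R*\rho)\Big|\le1 .
\end{equation}
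Apply \eqref{sum} to the periodization of $\rho$ from a large cube of blocks, take expectations, and divide by the number of blocks. The boundary terms vanish in the limit, so
\[
\E_\sigma e_0=\E_\sigma\int_{Q_0}\rho\,(\log\rho-1-\zeta+\tfrac12\Phi_R*\rho)+e_* .
\]
By Lemma \ref{defect}(i) and \eqref{pure} we have $|\E_\sigma e_0|\le C\lambda^{11}R^d$. Eliminating the interaction by means of \eqref{EL} gives
\begin{equation}\label{virial}
\Big|(2+\zeta)\,\E_\sigma|\rho_0|-2e_*-\E_\sigma\int_{Q_0}\rho\log\rho\Big|\le C\lambda^{11}R^d .
\end{equation}

The entropies of the two phases are very different. Lemma \ref{defect}(iii) and \eqref{pure} give $\E_\sigma w_{0,\sigma}\le CR^d/\lambda$. For $\sigma=1$, Lemma \ref{block}(iv) then yields
\[
\E_1\int_{Q_0}\rho\log\rho\le C\lambda^{19}R^d .
\]
For $\sigma=2$, Lemma \ref{block}(ii) gives $\E_2|\rt_0|\ge P/2$. The inequality $\rho\log\rho\ge\rho\log q+\rho-q$ with $q=1+\mathrm e^b\mu$ shows that
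\[
\E_2\int_{Q_0}\rho\log\rho\ge(b-1)\E_2|\rt_0|-R^d\ge c\lambda^{20}R^d .
\]
Since $\zeta>0$, it follows from \eqref{virial} that $\E_2|\rho_0|>\E_1|\rho_0|$. Translating $\eta_1$ and $\eta_2$ by an independent uniform vector in $Q_0$ gives stationary Gibbs processes with the different intensities $NR^{-d}\E_\sigma|\rho_0|$. Thus $\tilde\Phi/N$ has a first-order phase transition at $N\mathrm e^{\zeta(t)}$ for all large $N$, with a threshold that does not depend on $\tilde\Phi$.

\medskip\noindent\textit{The choice of $\Phi$.} Convolve $\Phi_R$ with a narrow radially decreasing mollifier, which preserves monotonicity. Add a small multiple of a smooth radial function that has negative radial derivative for $0<|x|<11dR$ and vanishes beyond. We can arrange that the result is within $R^{-4d}/2$ of $\Phi_R$ in the uniform norm, and as close as we wish in $C^{n_0}$. Rescale it as in Lemma \ref{mono} and call it $\Phi$. Rescaling multiplies the activity and the inverse temperature by constants, so the theorem follows. \qed

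\begin{remark}
The theorem says nothing about the Gaussian potential itself or about hard spheres. It also leaves open whether either phase is crystalline. The proof uses only the value of the optimal packing density, and not the structure of optimal packings, which is why it works in every dimension.
\end{remark}

\appendix

\section{Random shells}\label{app}

We prove Lemma \ref{shell}. Let the $o_j$ with $0\le j\le3dR/\delta$ be independent Bernoulli variables with mean $p=\lambda^{19}R^{-d}$, and let $o_j=0$ for larger $j$. Then $\E W=\Wb$. Write $[F]$ for the average of $F(x)$ over the ball $|x|\le R^{-2}$. For points $y_0,\dots,y_n$ with $n\le\lambda^{1/2}R^d$, call $x$ \textit{free} if $o_j=0$ whenever $\big|j\delta-|x-y_l|\big|\le4\delta$ for some $l\ge1$. Put
\[
F_1(x)=\one\{x\text{ is free}\},\qquad F_2(x)=F_1(x)W(x-y_0),\qquad F_3(x)=\exp\Big(-\lambda^4\sum_{l=1}^nV(x-y_l)\Big).
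\]
All three take values in $[0,R]$, since $V\ge-\lambda^{12}R^{-d}$. Points with $|y_l|>4dR$ have no effect.

\begin{lemma}\label{conc}
With positive probability, $\big|[F_i]-\E[F_i]\big|\le R^{-d-2}$ for $i=1,2,3$ and all such $y_0,\dots,y_n$.
\end{lemma}
\begin{proof}
A spherical shell of width $s$ covers a fraction at most $CsR^2$ of the ball. Each $F_i(x)$ depends on at most $9(n+1)$ of the $o_j$, and a given $o_j$ matters for a fraction at most $C(n+1)\delta R^2$ of the points $x$. So changing $o_j$ changes $[F_i]$ by at most $c_j$, where
\[
\sum_jc_j\le9(n+1)R,\qquad\max_jc_j\le C(n+1)R^3\delta,\qquad\sum_jc_j^2\le R^{2d+5}\delta .
\]
The bounded differences inequality \citep{McD} states that a deviation by more than $s$ from the mean has probability at most $2\exp(-2s^2/\sum_jc_j^2)$. For $s=R^{-d-3}$ this is at most $2\exp(-R^{16d-11})$. There are at most $\exp(R^{d+1})$ relevant tuples in the grid $\delta^2\Z^d$, so a union bound covers them all.

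Moving the points to the grid changes $[F_i]$ by at most $C(n+1)R^4\delta$, whatever the $o_j$ are. Indeed, $W$ and $V$ are $C\delta^{-1}$-Lipschitz, and $F_1$ changes only on $CnR/\delta$ shells of width $C\delta^2$.
\end{proof}

Fix a realization as in Lemma \ref{conc}. By translating the points, we may center the ball anywhere.

For (a), take $n=0$. Then the average of $V$ over every ball of radius $R^{-2}$ is at most $R^{-d-2}$ in modulus. Integrating over the center gives $\int W\le a+1$, hence $\int|V|\le C\lambda^{12}$. Replace $f$ by its moving average over such balls, which changes it by at most $R^{-1}$. We obtain $|V*f|\le CR^{-1}+C\lambda^{12}R^{-1}\le1$.

For (c), let $F$ be the set of free points of the ball. We have $\E[F_1]\ge(1-p)^{9n}\ge2/R$, because $pn=o(\log R)$. So $[F_1]\ge1/R$. Conditioning on $x$ being free only sets some of the $o_j$ to zero, whence $\E[F_2]\le\lambda^{12}R^{-d}\E[F_1]$. Lemma \ref{conc} now gives $[F_2]\le2\lambda^{12}R^{-d}[F_1]$ for every $y_0$.

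For (b), suppose first that $y_1,\dots,y_n$ lie in distinct unit cubes, so that we may assume $n\le CR^d$. Write
\[
\lambda^4\sum_lV(x-y_l)=\lambda^{-3}\sum_j(o_j-p)a_j(x),\qquad a_j\ge0,\quad\sum_ja_j\le n .
\]
If $|y_l-y_{l'}|\ge1$, then $|x-y_l|$ and $|x-y_{l'}|$ are within $2\delta$ of each other only for $x$ in a slab of width $CR\delta$. These slabs together cover a fraction at most $1/R$ of the ball. Outside them, the points contributing to one $a_j$ have mutual distances less than $1$, so $a_j\le2^d$. Since $\E\,\mathrm e^{-s(o_j-p)}\le\mathrm e^{ps^2/2}$ for $s\ge0$, we get
\[
\E[F_3]\le1+\exp(2^d\lambda^{-6}pn),\qquad\text{and hence}\qquad[F_3]\le\exp(C\lambda^{13}).
\]
Now let $\alpha$ be as in (b). In each unit cube $A$ choose, with probability $\alpha(A)/C_0$, one point distributed according to the normalized restriction of $\alpha$. The resulting point process has intensity measure $\alpha/C_0$. By Jensen's inequality,
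\[
\big[\exp(-\lambda^4\,V*\alpha/C_0)\big]\le\exp(C\lambda^{13}).
\]
By Markov's inequality, the set $\{V*\alpha<-\lambda^{10}\}$ covers a fraction at most $\exp(C\lambda^{13}-\lambda^{14}/C_0)$ of every ball of radius $R^{-2}$. Covering a cube of side $R$ by such balls with bounded overlap proves (b). \qed

\end{document}
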